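\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

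\title[Discontinuous Lyapunov exponents over the cat map]{Discontinuity in the energy of the Lyapunov exponent for $C^r$ potentials over the cat map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators whose potential is sampled along the orbits of the cat map, or of any hyperbolic toral automorphism. For every finite $r$ we find a $C^r$ potential whose Lyapunov exponent is discontinuous on a set of energies of positive Hausdorff dimension. For the cat map and $r<2$, this set has positive Lebesgue measure. Near each of its points the Craig--Simon log-H\"older bound for the density of states is attained, and there is no uniform large deviation estimate. Such examples appear immediately beyond the fiber bunching threshold. We also show that large deviations at a fixed energy can be arbitrarily slow. This confirms, in every finite smoothness, an expectation of Gou\"ezel and Stoyanov.
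\end{abstract}

\maketitle
\tableofcontents

\section{The Regularity Problem and Main Results}

\subsection{Introduction}
A potential which is read along the orbits of a chaotic map $T$ is expected to act on a quantum particle like a random one. The standard model is the family of operators
\begin{equation}\label{e.H}
(H_{V,x}\psi)_n=\psi_{n+1}+\psi_{n-1}+V(T^nx)\psi_n\qquad\text{on }\ell^2(\Z),
\end{equation}
where $T$ is uniformly hyperbolic and $V$ is H\"older continuous.

For non-constant, bounded, i.i.d.\ potentials, the Lyapunov exponent is positive, and both the exponent and the integrated density of states are H\"older continuous in the energy \cite{LP}. Much of this has been extended to \eqref{e.H}, first at small coupling \cite{ChS,BS}, and then under \emph{fiber bunching}, a condition which limits the growth of the transfer matrices \cite{BBB,DKP,ADZ2}. For non-constant $V$ of arbitrary size, Avila, Damanik and Zhang proved that the exponent is positive outside a discrete set of energies \cite{ADZ1}. The next steps in their approach to localization are continuity and large deviations, and they carried these out for small or locally constant $V$ \cite{ADZ2}.

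This leaves the following question. \emph{If $V$ is not small, is the Lyapunov exponent still continuous, and is the integrated density of states still H\"older continuous, at least outside a discrete set of energies?} We show that the answer is negative, however many derivatives are required of $V$, as long as their number is finite.

\begin{theorem}\label{t.cat}
Let $T=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\T^2$ with Lebesgue measure. For every $0<r<\infty$ there are $V\in C^r(\T^2)$ and a compact set $\cD\subset\R$ of positive Hausdorff dimension such that:
\begin{enumerate}[(1)]
\item The Lyapunov exponent of \eqref{e.H} is positive and discontinuous at every energy in $\cD$.
\item On no open interval which meets $\cD$ does the integrated density of states have a modulus of continuity $o(1/\log\frac1t)$.
\end{enumerate}
If $r<2$, then $\cD$ can be taken to have positive Lebesgue measure.
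\end{theorem}

\noindent
This is a special case of Theorem \ref{t.A} below. Part (2) is optimal: Craig and Simon proved that the modulus $O(1/\log\frac1t)$ is valid for all bounded ergodic potentials \cite{CS}.

\subsubsection*{Standing Assumptions and Notation}
From now on $T$ is a hyperbolic automorphism of $\T^d=\R^d/\Z^d$, and $\mu$ is Lebesgue measure. We write $\R^d=W^u\oplus W^s$ for the hyperbolic splitting and $\pi^u,\pi^s$ for its projections. We let
$$
\chi:=\lim_{n\to\infty}\tfrac1n\log\max(\|T^n\|,\|T^{-n}\|),\qquad h:=\log|\det T|_{W^u}|.
$$
Thus $h$ is the topological entropy of $T$, and $h=\chi$ when $d=2$. On $\R^d$ we use a norm $|v|=\max(|\pi^uv|,|\pi^sv|)$ in which $T^{-1}|_{W^u}$ and $T|_{W^s}$ contract by at least $e^{-\kappa}$, for some $\kappa>0$. A vector and its image in $\T^d$ are denoted by the same letter. For $x\in\T^d$, $|x|$ is the distance to $0$.

Potentials are real valued. The number $r>0$ need not be an integer, and $C^r$ is the usual Banach space. The \emph{transfer matrices} and the \emph{Lyapunov exponent} at the energy $E$ are
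$$
A^{V,E}(x):=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad
A^{V,E}_n(x):=A^{V,E}(T^{n-1}x)\cdots A^{V,E}(x),
$$
$$
L_V(E):=\lim_{n\to\infty}\frac1n\int\log\|A_n^{V,E}\|\,d\mu=\inf_{n\geq 1}\frac1n\int\log\|A_n^{V,E}\|\,d\mu .
$$
The \emph{density of states} $N_V$ is the $\mu$-average of the spectral measures of $H_{V,x}$ for the vector $\delta_0$. Its distribution function is the \emph{integrated density of states}.

\subsection{Discontinuity in the Energy}
Our main result controls the size of the jumps and the size of the set where they occur.

\begin{maintheorem}[\bf\emph{Discontinuity}]\label{t.A}
Suppose $r>0$, $\lambda'>\lambda>r\chi/2$, $0<\gamma\leq1$, and $\gamma<2h/(r\chi)$. There are $V\in C^r(\T^d)$ and a compact set $\cD\subset\R$ of positive $\gamma$-dimensional Hausdorff measure such that for every $E\in\cD$:
\begin{enumerate}[(1)]
\item \textbf{Jump:} $\displaystyle\liminf_{E'\to E}L_V(E')\leq \frac{r\chi}2<\lambda\leq L_V(E)$.
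\smallskip
\item \textbf{Concentration:} There are intervals $I_k$, whose endpoints converge to $E$, such that $\inf_k N_V(I_k)\log\frac1{|I_k|}>0$.
\smallskip
\item \textbf{Growth:} $\displaystyle\lim_{n\to\infty}\tfrac1n\log\max_x\|A_n^{V,E}(x)\|<\lambda'$.
\end{enumerate}
\end{maintheorem}

\noindent
This is proved in \S\ref{ss.proofA}. For the cat map the last condition on $\gamma$ reads $\gamma<2/r$, and we get Theorem \ref{t.cat}. Since $\lambda$ is arbitrary, the jumps can be as large as we wish.

\begin{remark}
Suppose $d=2$ and $r\leq1$. Fiber bunching at $E$ then means that the limit in (3) is less than $r\chi/2$. In that case $L_V$ is continuous at $E$, by the theorem of Backes, Brown and Butler \cite{BBB}, applied to a Markov coding of $T$. In Theorem \ref{t.A}, $\lambda'$ can be any number greater than $r\chi/2$. So the threshold is sharp in this range.
\end{remark}

\subsection{Failure of Large Deviation Estimates}
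The uniform large deviation estimate of \cite{ADZ2} bounds the measure in \eqref{e.ULD} below by $Ce^{-cn}$. Without fiber bunching, no uniform rate survives:

\begin{corollary}\label{c.ULD}
Let $V,\cD$ be as in Theorem \ref{t.A}, and let $J$ be a bounded open interval which meets $\cD$. For some $\eps>0$,
\begin{equation}\label{e.ULD}
\limsup_{n\to\infty}\ \sup_{E\in J}\ \mu\left\{x:\left|\tfrac1n\log\|A_n^{V,E}(x)\|-L_V(E)\right|>\eps\right\}>0 .
\end{equation}
\end{corollary}
\begin{proof}
Otherwise the continuous functions $E\mapsto\frac1n\int\log\|A_n^{V,E}\|d\mu$ would converge to $L_V$ uniformly on $J$.
\end{proof}

\noindent
Since $\cD$ is uncountable, removing a discrete set of energies does not help.

Next we fix the energy. Gou\"ezel and Stoyanov built a \emph{continuous} $\SL$-cocycle over a shift with arbitrarily slow large deviations. They expected similar examples to exist among H\"older cocycles with a small exponent \cite[Appendix A]{GS}. Such examples exist in every class $C^r$, and they can be of Schr\"odinger type:

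\begin{maintheorem}[\bf\emph{Arbitrarily Slow Large Deviations}]\label{t.B}
Suppose $r>0$, $\lambda>r\chi/2$, and $b_n\to0$. There are $V\in C^r(\T^d)$, an energy $E$ and integers $p_k\to\infty$ such that $L_V(E)\geq\lambda$ and
$$
\mu\left\{x:\tfrac1{p_k}\log\|A_{p_k}^{V,E}(x)\|<\tfrac1k\right\}>b_{p_k}\qquad(\forall k\geq1).
$$
\end{maintheorem}

\noindent
This is proved in \S\ref{ss.proofB}.

\begin{remark}
Our method needs an exponent greater than $r\chi/2$, so it says nothing about $C^\infty$ potentials. It uses both the past and the future of an orbit, so it does not apply to the doubling map. The theorems concern the estimates used to prove localization, and they do not disprove localization itself.
\end{remark}

\subsection{Historical Context}
For general ergodic potentials the Lyapunov exponent is only upper semi-continuous in the energy. It is continuous for analytic one-frequency quasi-periodic potentials \cite{BJ}.

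The closest earlier examples of discontinuity in the energy are almost periodic. Gan and Kr\"uger found limit-periodic potentials with a set of discontinuities of positive measure \cite{GK}. Xu and Zhang recently obtained a discontinuity for Gevrey potentials over Diophantine rotations \cite{XZ}. Before them, Wang and You had shown that the exponent of a smooth quasi-periodic operator can be discontinuous in the \emph{potential} \cite{WY}. The optimality of the Craig--Simon bound was known for limit-periodic operators \cite{KG}, and for the almost Mathieu operator with well approximated frequencies \cite{ALSZ}.

Over a mixing Markov shift, Duarte, Klein and Santos found a potential whose integrated density of states is far from H\"older continuous at an energy where the exponent vanishes \cite{DKS}. That potential is locally constant, and its exponent is continuous. Bocker and Viana showed that the exponent over a Bernoulli shift can be discontinuous as a function of the \emph{cocycle} in a H\"older topology \cite{BV}, and Butler brought such examples arbitrarily close to fiber bunching \cite{Bu}. In those two works the whole cocycle is perturbed. In Theorem \ref{t.A} the potential is fixed and only the energy varies.

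Our proof uses several known ideas. An exponent can be lowered by sending the unstable direction to the stable one. This is the mechanism of the Ma\~n\'e--Bochi theorem \cite{Bo} and of \cite{BV,Bu}, and our Baire argument follows the pattern of \cite{Bo}. The use of a tangency of high order to make such a perturbation $C^r$-small comes from \cite{WY}. Our background potential is flat on a Cantor set on which it takes many values, like Whitney's function \cite{Wh}.

The main new step is Proposition \ref{p.key}. It makes an eigenvalue of $H_{V,x}$ essentially independent of $x$ on a set of positive measure, by a $C^r$-small change of $V$. It works inside the spectrum, and it needs no estimate on the unperturbed cocycle beyond $L_V(E)>r\chi/2$. This is what allows us to repeat it at many energies.

\subsection{Guide to the Paper}
Section \ref{s.prelim} collects standard tools. In \S\ref{s.background} we build a potential for which a Cantor set of orbits see exactly one impurity. Section \ref{s.flatten} contains the perturbation. In \S\ref{s.proofs} we show that it concentrates the density of states and lowers the exponent by a fixed factor, and we deduce Theorems \ref{t.A} and \ref{t.B}. The appendix proves a known lemma on matrix products in the form we need.

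\section{Preliminaries on Schr\"odinger Cocycles}\label{s.prelim}

\subsection{The Density of States}
We use the following standard facts about continuous potentials, see \cite{CS,DF}.
\begin{enumerate}[(D1)]
\item $N_V$ has no atoms. For a.e.\ $x$, it is the weak limit as $R\to\infty$ of the normalized eigenvalue counting measures of the restrictions of $H_{V,x}$ to $\{1,\dots,R\}$.
\item \emph{Thouless formula:} $L_V(E)=\int\log|t-E|\,dN_V(t)$ for every $E\in\R$.
\item If $V_k\to V$ in measure and $\sup_k\|V_k\|_\infty<\infty$, then $N_{V_k}\to N_V$ weakly.
\item The distribution functions of $N_V$ and $N_{V'}$ differ by at most $\mu\{V\neq V'\}$.
\item $(V,E)\mapsto L_V(E)$ is upper semi-continuous on $C^0(\T^d)\times\R$.
\end{enumerate}
Here (D3) holds because the moments of $N_V$ are integrals of polynomials in the functions $V\circ T^n$. Fact (D4) follows from (D1) and eigenvalue interlacing, and (D5) holds because $L_V(E)$ is an infimum of continuous functions.

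\begin{lemma}\label{l.average}
Let $\nu$ be a compactly supported measure on $\R$ such that $\nu(I)\leq C|I|^\gamma$ for all intervals $I$, with $\gamma>0$. If $V_k\to V$ as in {\rm(D3)}, then $\int L_{V_k}d\nu\to\int L_Vd\nu$.
\end{lemma}
\begin{proof}
The function $P_\nu(t):=\int\log|t-E|\,d\nu(E)$ is continuous, and by (D2), $\int L_Vd\nu=\int P_\nu\,dN_V$. Now use (D3).
\end{proof}

\subsection{Exponents on the Invariant Subspaces of $T$}
Given matrices $A_1,A_2,\ldots$, we write $A_{i,j}:=A_j\cdots A_{i+1}$ for $0\leq i\leq j$. On $\R^2$ we use the Euclidean norm.

Suppose that $(A_n)$ is a bounded sequence in $\SL$ with
\begin{equation}\label{e.exponent}
\tfrac1n\log\|A_{0,n}\|\to L>0 .
\end{equation}
By the deterministic Oseledets theorem \cite{Ru}, there is a \emph{stable line} whose non-zero vectors satisfy $\frac1n\log|A_{0,n}v|\to-L$. All vectors outside it satisfy $\frac1n\log|A_{0,n}v|\to L$. The following is a form of Ruelle's perturbation theorem \cite[\S4]{Ru}. It is proved in Appendix \ref{a.ruelle}.

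\begin{lemma}\label{l.ruelle}
Assume \eqref{e.exponent}. Let $\kappa'>0$ and $A'_n\in\SL$.
\begin{enumerate}[(1)]
\item If $\|A_n'-A_n\|=O(e^{-\kappa'n})$, then $\frac1n\log\|A'_{0,n}\|\to L$.
\item For every $v$ outside the stable line and every $\eps>0$, there are $\delta,C>0$ as follows. If $|v'-v|\leq\delta$ and $\|A'_n-A_n\|\leq\delta e^{-\kappa'n}$ for all $n$, then
$$
|A'_{0,j}v'|\geq C^{-1}e^{(L-\eps)j},\qquad\|A'_{i,j}\|\leq Ce^{L(j-i)+\eps j}\qquad(0\leq i\leq j).
$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l.leaf}
Suppose $V\in C^r$ and $L_V(E)>0$. For Lebesgue-a.e.\ $y\in W^u$, the sequence $A^{V,E}(T^ny)$, $n\geq1$, satisfies \eqref{e.exponent} with $L=L_V(E)$. The same holds for the sequence $A^{V,E}(T^{-n}y)$ and a.e.\ $y\in W^s$.
\end{lemma}
\begin{proof}
The set of $y\in\T^d$ with the first property has full measure, by Kingman's theorem. It is invariant under translations by $W^s$, by Lemma \ref{l.ruelle}(1). So the first claim follows from Fubini's theorem.

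The exchange of the two coordinates of $\R^2$ conjugates each $A^{V,E}(x)$ to its inverse. Therefore reversing the order of a product of transfer matrices does not change its norm, and the second claim is the first claim for $T^{-1}$.
\end{proof}

\begin{definition}
An energy $E$ is \emph{regular} for $V$ if it is not an eigenvalue of $H_{V,y}$ for a.e.\ $y\in W^u$, and not an eigenvalue of $H_{V,y}$ for a.e.\ $y\in W^s$.
\end{definition}

\begin{lemma}\label{l.regular}
For each $V$, all but countably many energies are regular.
\end{lemma}
\begin{proof}
Let $\sigma_y$ be the sum of the spectral measures of $H_{V,y}$ for $\delta_0$ and $\delta_1$. Every eigenvalue of $H_{V,y}$ is an atom of $\sigma_y$. Average $\sigma_y$ against a Gaussian measure on $W^u$, and against one on $W^s$. An energy which is not regular is an atom of one of these two finite measures.
\end{proof}

\subsection{Rescaled Norms}
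For $\Lambda\geq1$, let $\|f\|_{r,\Lambda}$ be the $C^r(\R^d)$ norm of $y\mapsto f(y/\Lambda)$. It is non-increasing in $\Lambda$, and $\|f\|_{C^r}\leq\Lambda^r\|f\|_{r,\Lambda}$. Let $p:=\lfloor r\rfloor+1$.

\begin{lemma}\label{l.compose}
Given $\bar\chi>\chi$, $f\in C^r(\T^d)$ and $C_0>0$, there is $C>0$ as follows. Let $n\geq1$. Let $R$ be a smooth function on the cube $[-\|f\|_\infty,\|f\|_\infty]^{2n+1}$, whose partial derivatives of orders $0,\dots,p$ are bounded by $a$. If $\|\zeta\|_{r,e^{\bar\chi n}}\leq C_0$, then
$$
\|\zeta\cdot R(f\circ T^{-n},\dots,f\circ T^n)\|_{C^r}\leq Ca\,n^pe^{r\bar\chi n}.
$$
\end{lemma}
\begin{proof}
Let $\Lambda:=e^{\bar\chi n}$. For $|i|\leq n$ the matrices $T^i/\Lambda$ are uniformly bounded, so the norms $\|f\circ T^i\|_{r,\Lambda}$ are too. By the chain rule and the Leibniz rule, the norm $\|\cdot\|_{r,\Lambda}$ of the function in the statement is at most $Ca\,n^p$.
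\end{proof}

\section{A Cantor Set of Isolated Impurities}\label{s.background}

Fix $r,\lambda,\lambda',\gamma$ as in Theorem \ref{t.A}. For $E>2$, define $\lambda_E>0$ by $E=2\cosh\lambda_E$. This is the exponent of the zero potential. A potential on $\Z$ which equals $2\sinh\lambda_E=\sqrt{E^2-4}$ at the origin and vanishes elsewhere has the eigenvalue $E$, with eigenfunction $e^{-\lambda_E|n|}$. We will realize many such potentials along orbits of $T$.

\subsection{Homoclinic Digits}
We code a horseshoe by sums of homoclinic points, a standard device (see e.g.\ \cite{LS}). For $v\in\Z^d$, the vectors $\pi^uv$ and $-\pi^sv$ define the same point of $\T^d$, which is homoclinic to $0$. Distinct $v$ give distinct points, and these points are dense.

Let $\eps_0$ be an expansivity constant: if $|T^nx|\leq\eps_0$ for all $n\in\Z$, then $x=0$. Fix $\delta_0>0$ with $2\delta_0/(1-e^{-\kappa})<\eps_0/2$. Since $\gamma<2h/(r\chi)$, we can also fix $h'<h$ such that
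\begin{equation}\label{e.omega}
\omega:=2h'/\gamma>r\chi .
\end{equation}
Let $\tau$ be a large integer and $q:=\lceil e^{h'\tau}\rceil$, so that $2\leq q<e^{h\tau}$. The symmetric convex body $\{|\pi^uv|\leq\delta_0,\ |T^\tau\pi^sv|\leq\delta_0\}$ has volume $\mathrm{const}\cdot e^{h\tau}$. By Blichfeldt's principle, the number of lattice points it contains is at least $2^{-d}$ times its volume. So for large $\tau$ there are distinct homoclinic points $\xi_0=0,\xi_1,\dots,\xi_{q-1}$ such that
\begin{equation}\label{e.digits}
|T^n\xi_i|\leq\delta_0e^{-\kappa\dist(n,[0,\tau])}\qquad\text{if }n\leq0\text{ or }n\geq\tau .
\end{equation}

On $\Sigma:=\{0,\dots,q-1\}^\Z$, define
$$
\Pi(a):=\sum_{j\in\Z}T^{-j\tau}\xi_{a_j}\in\T^d .
$$
This map is continuous, and it intertwines the left shift with $T^\tau$.

The point $\Pi(a)$ determines $a_0$. Indeed \eqref{e.digits} gives $|T^n(\Pi(a)-\xi_{a_0})|<\eps_0/2$ for $0\leq n\leq\tau$. So if $\Pi(a)=\Pi(a')$, then $|T^n(\xi_{a_0}-\xi_{a_0'})|\leq\eps_0$ for these $n$. The same holds for all other $n$ by \eqref{e.digits}, whence $a_0=a_0'$. Consequently there are $\delta_1>0$ and a smooth $\varphi:\T^d\to[0,q-1]$ such that
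\begin{equation}\label{e.read}
\varphi(x)=a_0\quad\text{whenever }|x-\Pi(a)|\leq2\delta_1 .
\end{equation}

The compact invariant set $X:=\bigcup_{0\leq i<\tau}T^i\Pi(\Sigma)$ has entropy at most $\frac1\tau\log q<h$, so $X\neq\T^d$. Fix a homoclinic point $z_0\notin X$. Then fix $\rho_0>0$, smaller than the distance from $z_0$ to $X\cup\{T^nz_0:n\neq0\}$.

\subsection{The Set of Energies}
Fix $\lambda''\in(\lambda,\lambda')$. Let $v_1:=2\sinh\lambda$, $v_2:=2\sinh\lambda''$, and $\beta:=q^{-1/\gamma}\leq1/q$. To a sequence $(c_i)_{i\geq1}$ of digits in $\{0,\dots,q-1\}$ we associate the energy
\begin{equation}\label{e.F}
\sqrt{4+v^2},\qquad\text{where }v=v_1+(v_2-v_1)\sum_{i\geq1}c_i\beta^i\in[v_1,v_2].
\end{equation}
Let $F$ be the compact set of these energies, and let $\nu$ be their distribution when the digits are independent and uniform. Then $\lambda\leq\lambda_E\leq\lambda''$ on $F$. If $\gamma=1$, then $F$ is an interval.

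The $q^k$ sums $\sum_{i\leq k}c_i\beta^i$ are $\beta^k$-separated, each has probability $q^{-k}=\beta^{\gamma k}$, and the remainder of the series lies in $[0,\beta^k]$. The map $v\mapsto\sqrt{4+v^2}$ is bi-Lipschitz on $[v_1,v_2]$. Hence
\begin{equation}\label{e.ahlfors}
C^{-1}t^\gamma\leq\nu([E-t,E+t])\leq Ct^\gamma\qquad(E\in F,\ 0<t\leq1).
\end{equation}
In particular, $\nu$ has no atoms and $\supp\nu=F$.

\subsection{The Background Potential}
Let $0<\rho<\rho_0/2$. Choose a smooth $\zeta:\T^d\to[0,1]$ which is supported in $B(z_0,\rho)$ and equals $1$ on $B(z_0,\rho/2)$. For a large integer $j_0$, let
$$
Z:=\{z_0+\Pi(a):a\in\Sigma,\ a_j=0\text{ for }|j|\leq j_0\},\qquad Y:=\overline{\textstyle\bigcup_{n\in\Z}T^nZ}.
$$
Consider $T^nz=T^nz_0+T^n\Pi(a)$, for $z\in Z$. As $j_0\to\infty$, the second term tends to zero uniformly for $|n|\leq j_0\tau/2$, and the first term does so for $|n|\geq j_0\tau/2$. So we can choose $j_0=j_0(\rho)$ such that
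\begin{equation}\label{e.Z}
Z\subset B(z_0,\rho/4),\qquad\dist(Y\setminus Z,z_0)\geq\tfrac34\rho_0,\qquad|T^{j\tau}z_0|\leq\delta_1\ \text{ for }|j|>j_0 .
\end{equation}
In particular $Y$ is a proper closed invariant subset of $\T^d$, and $0\in Y\setminus Z$.

For $k\geq1$, let $\beta_{j_0+k}:=\beta^{2k-1}$ and $\beta_{-j_0-k}:=\beta^{2k}$. Define
\begin{equation}\label{e.Vstar}
V_*:=\zeta\cdot\Bigl(v_1+(v_2-v_1)\sum_{|j|>j_0}\beta_j\,\varphi\circ T^{j\tau}\Bigr).
\end{equation}
Since $\beta^2\leq e^{-\omega\tau}$, we have $\beta_j\leq Ce^{-\omega|j|\tau}$. By \eqref{e.omega} and Lemma \ref{l.compose}, $V_*\in C^r$.

By \eqref{e.Z}, $V_*$ vanishes near the compact set $Y\setminus Z$. If $z=z_0+\Pi(a)\in Z$ and $|j|>j_0$, then $\varphi(T^{j\tau}z)=a_j$, by \eqref{e.read} and \eqref{e.Z}. Comparing with \eqref{e.F}, we find:
\begin{equation}\label{e.realize}
\text{For every $E\in F$ there is $z\in Z$ such that }V_*(z)=2\sinh\lambda_E .
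\end{equation}

\begin{lemma}\label{l.background}
There is an integer $n_0$ such that for all $\rho$ small enough, $V=V_*$ satisfies
\begin{equation}\label{e.open}
\int L_V\,d\nu>\lambda\qquad\text{and}\qquad\max_{x\in\T^d,\,E\in F}\|A_{n_0}^{V,E}(x)\|<e^{\lambda'n_0}.
\end{equation}
\end{lemma}
\begin{proof}
The set $F$ and the measure $\nu$ do not depend on $\rho$. We have $0\leq V_*\leq v_2$, and $V_*\to0$ in measure as $\rho\to0$. By Lemma \ref{l.average}, $\int L_{V_*}d\nu\to\int\lambda_E\,d\nu(E)>\lambda$.

Consider a product of $n$ transfer matrices at $E\in F$, in which one potential value lies in $[0,v_2]$ and the others vanish. Its norm is at most $Ce^{\lambda''n}$, with $C$ independent of $\rho$. Choose $n_0$ such that $Ce^{\lambda''n_0}<e^{\lambda'n_0}$. As $z_0$ is not periodic, for small $\rho$ no orbit visits $B(z_0,\rho)$ twice in $n_0$ steps.
\end{proof}

We fix such a $\rho$ for the rest of the paper. Let
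$$
\cV_0:=\{V\in C^r(\T^d):V=V_*\text{ on a neighborhood of }Y\},
$$
and let $\cV$ be the closure of $\cV_0$ in $C^r$. This is a complete metric space.

\section{Flattening an Eigenvalue}\label{s.flatten}

\begin{proposition}\label{p.key}
There is $c\in(0,1)$ with the following property. Suppose that $V\in\cV_0$, that $E\in F$ is regular for $V$, and that $L:=L_V(E)>r\chi/2$. For every $\eps>0$ there are $V_m\in\cV_0$, integers $n_m\to\infty$ and Borel sets $G_m\subset\T^d$ such that $V_m\to V$ in $C^r$, and for all large $m$:
\begin{enumerate}[(a)]
\item $\mu\{V_m\neq V\}\leq1/n_m$ and $\mu(G_m)\geq c/n_m$.
\item $G_m\cap T^jG_m=\varnothing$ for $0<j\leq3n_m$.
\item For each $x\in G_m$ there is $\psi\in\R^\Z$ such that $\psi_0=1$,
$$
(H_{V_m,x}\psi)_j=E\psi_j\ \text{ for }|j|\leq n_m,\qquad|\psi_j|\leq e^{-(L-\eps)|j|}\ \text{ for }|j|\geq\sqrt{n_m}.
$$
\item $\|A_{2n+1}^{V_m,E}(T^{-n}x)\|\leq e^{\eps n}$ for $x\in G_m$ and $\sqrt{n_m}\leq n\leq n_m$.
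\end{enumerate}
\end{proposition}

The proof occupies this section, and the idea is as follows. Let $M^\pm(x)$ be the values at $\pm1$ of the two half-line solutions which decay and equal $1$ at the origin. They form an eigenfunction exactly when $V(x)=E-M^+(x)-M^-(x)$. We impose this equation on a small box near $Z$, where it already holds approximately. The functions $M^\pm$ are only measurable. We expand them in series, and cut off each term where it is badly behaved.

Fix $V,E,\eps$ as in the proposition. By \eqref{e.realize}, there is $z=z_0+\Pi(a)\in Z$ with
\begin{equation}\label{e.z}
V_*(z)=2\sinh\lambda_E=E-2e^{-\lambda_E}.
\end{equation}
Fix $\bar\chi>\chi$ such that
\begin{equation}\label{e.chibar}
r\bar\chi<\min(\omega,2\lambda_E,2L).
\end{equation}
The letter $C$ will denote constants which do not depend on $m$, $n$ or $x$.

\subsection{The Boxes}\label{ss.boxes}
Since $W^u$ is dense in $\T^d$ and $Y$ is closed, invariant and proper, $Y$ does not contain the unit ball of $W^u$. Inside this unit ball, fix a closed ball $D^u$ which is disjoint from $Y$. Let $D^s$ be the unit ball of $W^s$. These choices do not depend on $V,E,\eps$.

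Define $z_m\in Z$ like $z$, but with the digits $a_j$ replaced by $0$ for $|j|\tau>m-\sqrt m$. By \eqref{e.digits}, $T^mz_m$ is represented by a vector of $W^s$ which tends to zero as $m\to\infty$. Likewise, $T^{-m}z_m$ is represented by a vector of $W^u$ which tends to zero. Let
$$
B_m:=\{x_m(u,s):u\in D^u,\ s\in D^s\},\qquad x_m(u,s):=z_m+T^{-m}u+T^ms .
$$
For large $m$ this parametrization is injective, and $\mu(B_m)=c_0e^{-2hm}$, where $c_0$ is the volume of $D^u+D^s$. For $x=x_m(u,s)$ we have
\begin{equation}\label{e.exit}
T^mx=u+s',\qquad T^{-m}x=s+u',
\end{equation}
where $s'\in W^s$ and $u'\in W^u$ tend to zero as $m\to\infty$, uniformly in $u,s$. In particular $T^mB_m$ misses $Y$ for large $m$, and therefore so does $B_m$.

If $x\in B_m$ and $|n|\leq m$, then $|T^nx-T^nz_m|\leq e^{-\kappa(m-|n|)}$. Recall that $V$ vanishes near the compact set $Y\setminus Z$, which contains $0$. So there is $\ell=\ell(V)\geq1$ such that, with $m':=m-\ell$,
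\begin{gather}
V(T^nx)=0\qquad(x\in B_m,\ 0<|n|\leq m'),\label{e.free}\\
V(T^{-n}u)=V(T^ns)=0\qquad(u\in D^u,\ s\in D^s,\ n\geq\ell).\label{e.free2}
\end{gather}
For large $m$ we also have $V=V_*$ and $\zeta=1$ on $B_m$, and $\varphi\circ T^{j\tau}=a_j$ on $B_m$ whenever $j_0\tau<|j|\tau\leq m-\sqrt m$. So $V>0$ on $B_m$, and
\begin{equation}\label{e.flat}
V-V_*(z)=(v_2-v_1)\sum_{|j|\tau>m-\sqrt m}\beta_j(\varphi\circ T^{j\tau}-a_j)\qquad\text{on }B_m .
\end{equation}

Fix a smooth function on $D^u\times D^s$ which has compact support in the interior and equals $1$ on a proportion at least $\frac9{10}$ of the volume. Transport it to $B_m$ by $x_m$, extend it by zero, and call the result $\zeta_m$. Then $\|\zeta_m\|_{r,e^{\bar\chi m}}\leq C$.

\begin{lemma}\label{l.flat}
$\|\zeta_m\cdot(V-V_*(z))\|_{C^r}\to0$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{l.compose} to the $j$-th term of \eqref{e.flat}, with $n=\max(m,|j|\tau)\leq|j|\tau+\sqrt m$. This gives the bound
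$$
Ce^{r\bar\chi\sqrt m}\sum_{|j|\tau>m-\sqrt m}(|j|\tau+\sqrt m)^pe^{-(\omega-r\bar\chi)|j|\tau},
$$
which tends to zero by \eqref{e.chibar}.
\end{proof}

\begin{lemma}\label{l.returns}
There is $C_1$, depending only on $T,D^u,D^s$, such that for all large $m$ and all $j\geq1$,
$$\mu(B_m\cap T^{-j}B_m)\leq C_1(e^{-hj}+e^{-2hm})\,\mu(B_m).$$
\end{lemma}
\begin{proof}
Fix $s\in D^s$, and suppose $T^jx_m(u,s)=x_m(\tilde u,\tilde s)$. Lift this equation to $\R^d$ and apply $T^{-m}$. We obtain
$$
T^{j-2m}u-T^{-2m}\tilde u-\tilde s+w=v\in\Z^d,
$$
where $w$ does not depend on $u,\tilde u,\tilde s$. So $v$ lies within distance $1$ of $w+T^{j-2m}D$, where $D$ is the unit ball of $W^u$.

If $j\leq2m$, then $T^{j-2m}D\subset D$, and the number of such $v$ is bounded. If $j\geq2m$, then $T^{j-2m}D\supset D$, and a comparison of volumes shows that this number is $O(e^{h(j-2m)})$. Once $v$ is given, the $W^u$-component of the equation confines $u$ to a translate of $T^{-j}D^u$. This set has $e^{-hj}$ times the volume of $D^u$. Multiply the two bounds and integrate over $s$.
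\end{proof}

\subsection{A Series for the Decaying Solution}
Let $t=(t_1,t_2,\ldots)$ be a sequence with $|t_i|\leq\|V\|_\infty$ and
$$
t_1=\dots=t_{m'}=0 .
$$
We regard $t_i$, $i>m'$, as independent variables. Let $A_i:=\left(\begin{smallmatrix}E-t_i&-1\\1&0\end{smallmatrix}\right)$, let $U_n$ and $U'_n$ be the first and second columns of $A_{0,n}$, and let
$$
M_n:=-\frac{\langle U_n',U_n\rangle}{|U_n|^2}.
$$
This is the value of $M$ which minimizes $|A_{0,n}\binom M1|$. Let $U^\perp$ denote the rotation of $U$ by $\frac\pi2$. Since $\det A_{0,n}=1$,
\begin{equation}\label{e.leastsquares}
U_n'+M_nU_n=U_n^\perp/|U_n|^2 .
\end{equation}
Apply $A_{n+1}$ and take the scalar product with $U_{n+1}$. This gives
\begin{equation}\label{e.Delta}
\Delta_n:=M_{n+1}-M_n=-\frac{\langle A_{n+1}U_n^\perp,A_{n+1}U_n\rangle}{|U_n|^2\,|A_{n+1}U_n|^2}.
\end{equation}
The right side is a smooth function of $t_{n+1}$ and $U_n\neq0$, homogeneous of degree $-2$ in $U_n$.

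The first $m'$ matrices are equal, with eigenvectors $(e^{\pm\lambda_E},1)$ and eigenvalues $e^{\pm\lambda_E}$. So
\begin{equation}\label{e.start}
C^{-1}e^{\lambda_Em'}\leq|U_{m'}|\leq\|A_{0,m'}\|\leq Ce^{\lambda_Em'},
\end{equation}
and $U_{m'}/|U_{m'}|$ converges to the unit vector $v$ in the direction of $(e^{\lambda_E},1)$. Also $|U'_{m'}+e^{-\lambda_E}U_{m'}|\leq Ce^{-\lambda_Em'}$. Comparing this with \eqref{e.leastsquares}, we see that the constant $M_{m'}$ satisfies
\begin{equation}\label{e.Mfree}
|M_{m'}-e^{-\lambda_E}|\leq Ce^{-2\lambda_Em'} .
\end{equation}

For $n\geq m'$, we expect $\log|U_n|$ to be close to
$$
g(n):=\lambda_Em'+L(n-m')\geq n\min(\lambda_E,L).
$$
Let $\eta>0$, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. The following smooth function of $t$ detects deviations from this behavior:
$$
S_n:=e^{-2\eta n}\Bigl(\frac{e^{2g(n)}}{|U_n|^2}+\sum_{m'\leq i<j\leq n}e^{-2L(j-i)}\|A_{i,j}\|_2^2\Bigr).
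$$
Fix a smooth $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let
$$
R_n:=\theta(S_n)\,\Delta_n .
$$
This is a smooth function of $t_{m'+1},\dots,t_{n+1}$.

\begin{lemma}\label{l.derivatives}
The partial derivatives of $R_n$ of orders $0,\dots,p$ are bounded by $Ce^{-2g(n)+K\eta n}$, where $K$ depends only on $p$.
\end{lemma}
\begin{proof}
We only need to consider points where $S_n\leq2$. There
\begin{equation}\label{e.controlled}
|U_n|\geq\tfrac12e^{g(n)-\eta n},\qquad\|A_{i,j}\|\leq2e^{L(j-i)+\eta n}\qquad(m'\leq i\leq j\leq n).
\end{equation}
A non-zero partial derivative of $A_{i,j}$ of order $k\leq p$ is obtained by replacing $k$ factors by $\diag(-1,0)$. The other factors form $k+1$ blocks, each of which satisfies \eqref{e.controlled}. So this derivative has norm at most $Ce^{L(j-i)+(p+1)\eta n}$. By \eqref{e.start} and \eqref{e.controlled}, the derivatives of $U_n=A_{m',n}U_{m'}$ of order at most $p$ are then bounded by $Ce^{(p+2)\eta n}|U_n|$.

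By homogeneity and the chain rule, the derivatives of $\Delta_n$ and of $|U_n|^{-2}$ are bounded by $Ce^{p(p+2)\eta n}|U_n|^{-2}$. Hence the derivatives of $S_n$ are bounded by $Cn^2e^{K'\eta n}$, with $K'=K'(p)$. To finish, apply the chain rule and the Leibniz rule to $\theta(S_n)\Delta_n$, use \eqref{e.controlled}, and bound the powers of $n$ by $Ce^{\eta n}$.
\end{proof}

By \eqref{e.chibar}, we can now fix $\eta$ such that
\begin{equation}\label{e.eta}
0<\eta<\min(L,\eps/5),\qquad r\bar\chi+K\eta<2\min(\lambda_E,L).
\end{equation}
For $x\in\T^d$, let $R_n^\pm(x)$ and $S_n^\pm(x)$ be the values of $R_n$ and $S_n$ at $t_i=V(T^{\pm i}x)$, $i>m'$. Define
\begin{equation}\label{e.Vm}
\widetilde M^\pm:=M_{m'}+\sum_{n\geq m'}R_n^\pm,\qquad V_m:=V+\zeta_m\cdot(E-\widetilde M^+-\widetilde M^--V).
\end{equation}

\begin{lemma}\label{l.small}
$V_m\in\cV_0$ for large $m$, and $V_m\to V$ in $C^r$.
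\end{lemma}
\begin{proof}
By \eqref{e.z},
$$
V_m-V=\zeta_m\cdot(V_*(z)-V)+2\zeta_m\cdot(e^{-\lambda_E}-M_{m'})-\sum_{n\geq m'}\zeta_m\cdot(R_n^++R_n^-).
$$
The first term tends to zero by Lemma \ref{l.flat}. The second has $C^r$ norm at most $Ce^{(r\bar\chi-2\lambda_E)m}$, by \eqref{e.Mfree}. For the third, use Lemma \ref{l.derivatives}, and Lemma \ref{l.compose} with $n+\ell\geq m$ in place of $n$:
$$
\|\zeta_mR_n^\pm\|_{C^r}\leq Cn^p\exp\bigl[(r\bar\chi+K\eta-2\min(\lambda_E,L))\,n\bigr].
$$
By \eqref{e.eta}, the sum over $n\geq m'$ converges and tends to zero as $m\to\infty$. Finally, $V_m-V$ is supported in the compact set $B_m$, which misses $Y$.
\end{proof}

\subsection{Most Points Are Unaffected by the Cutoffs}
Call $x\in B_m$ \emph{good} if $S_n^+(x)\leq1$ and $S_n^-(x)\leq1$ for all $n\geq m'$.

\begin{lemma}\label{l.good}
The proportion of good points in $B_m$ tends to $1$.
\end{lemma}
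\begin{proof}
For $u\in D^u$, let $y:=T^{-\ell}u$. By Lemma \ref{l.leaf} and the regularity of $E$, for a.e.\ $u$ the sequence $A^{V,E}(T^iy)$, $i\geq1$, satisfies \eqref{e.exponent}, and $E$ is not an eigenvalue of $H_{V,y}$. Fix such a $u$.

The vector $(e^{\lambda_E},1)$ is not on the stable line of this sequence. Indeed by \eqref{e.free2}, the solution of $H_{V,y}\psi=E\psi$ with $(\psi_1,\psi_0)=(e^{\lambda_E},1)$ equals $e^{\lambda_Ei}$ for $i\leq1$. If it also decayed at $+\infty$, then $E$ would be an eigenvalue.

Let $x=x_m(u,s)$. By \eqref{e.exit}, $T^{m'}x-y$ is a vector of $W^s$ which tends to zero, uniformly in $s$. So with $\kappa':=\kappa\min(r,1)$,
$$
\sup_{i\geq1}\,e^{\kappa'i}\,|V(T^{m'+i}x)-V(T^iy)|\longrightarrow0\qquad\text{as }m\to\infty .
$$
Recall that $U_{m'}/|U_{m'}|\to v$. Thus for large $m$ we can apply Lemma \ref{l.ruelle}(2), with $\eta/2$ in place of $\eps$. Together with \eqref{e.start}, it gives
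$$
|U_n|\geq C(u)^{-1}e^{g(n)-\eta n/2},\qquad\|A_{i,j}\|\leq C(u)e^{L(j-i)+\eta n/2}\qquad(m'\leq i\leq j\leq n).
$$
So $S_n^+(x)\leq C'(u)\,n^2e^{-\eta n}$, with $C'(u)$ independent of $m,n,s$. For large $m$, this is at most $1$ for all $n\geq m'$.

The same argument for $T^{-1}$ treats $S_n^-$, for a.e.\ $s\in D^s$. So for a.e.\ $(u,s)$, the point $x_m(u,s)$ is good for all large $m$. The lemma follows by dominated convergence.
\end{proof}

\subsection{Proof of Proposition \ref{p.key}}
Let $c_1:=\min(\frac1{c_0},\frac1{24C_1})$, $c:=c_0c_1/4$, and $n_m:=\lfloor c_1e^{2hm}\rfloor$. Note that $c$ does not depend on $V,E,\eps$. Let
$$
G_m:=\{x\in B_m:x\text{ is good},\ \zeta_m(x)=1,\ T^jx\notin B_m\text{ for }0<|j|\leq3n_m\}.
$$
Lemma \ref{l.small} gives the convergence of $V_m$, and (b) holds by definition.

\medskip\noindent
\emph{Proof of (a).} Since $V>0$ on $B_m$, \eqref{e.free} excludes returns to $B_m$ at times $0<|j|\leq m'$. By Lemma \ref{l.returns} and the invariance of $\mu$, the proportion of points of $B_m$ which return at some time $0<|j|\leq3n_m$ is at most
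$$
2C_1\sum_{j=m'}^{3n_m}(e^{-hj}+e^{-2hm})\leq o(1)+6C_1c_1\leq o(1)+\tfrac14 .
$$
With Lemma \ref{l.good}, this gives $\mu(G_m)\geq\frac12\mu(B_m)\geq c/n_m$ for large $m$. Also $\mu\{V_m\neq V\}\leq\mu(B_m)\leq1/n_m$.

\medskip\noindent
\emph{Proof of (c).} Let $x\in G_m$ and $t_i:=V(T^ix)$. By \eqref{e.free}, $t_1=\dots=t_{m'}=0$. Since $x$ is good, $R_n=\Delta_n$ for all $n\geq m'$, so $\widetilde M^+(x)=\lim M_n$. Define $\psi_n$ for $n\geq0$ by
$$
\binom{\psi_{n+1}}{\psi_n}:=A_{0,n}\binom{\widetilde M^+(x)}1=U_n'+\widetilde M^+(x)U_n .
$$
For $n\geq m'$, \eqref{e.start} and \eqref{e.controlled} give $\|A_{0,n}\|\leq Ce^{g(n)+\eta n}$. By \eqref{e.leastsquares}, \eqref{e.Delta} and \eqref{e.controlled},
\begin{equation}\label{e.decay}
|(\psi_{n+1},\psi_n)|\leq\frac1{|U_n|}+|U_n|\sum_{j\geq n}|\Delta_j|\leq Ce^{-g(n)+3\eta n}.
\end{equation}
Define $\psi_{-n}$ in the same way from $t_i:=V(T^{-i}x)$. Both definitions give $\psi_0=1$.

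By construction, $\psi$ solves the eigenvalue equation for $V$ at every site $j\neq0$, and $V_m(T^jx)=V(T^jx)$ for $0<|j|\leq n_m$. Since $\zeta_m(x)=1$, \eqref{e.Vm} gives $\psi_1+\psi_{-1}+V_m(x)=E$. This is the equation for $V_m$ at $j=0$. Finally, $g(n)=Ln+O(m)$ and $m=o(\sqrt{n_m})$, so \eqref{e.decay} and \eqref{e.eta} imply the decay in (c).

\medskip\noindent
\emph{Proof of (d).} For $A,B\in\SL$ and $|w|\geq1$,
\begin{equation}\label{e.AB}
\|AB^{-1}\|\leq|Aw|\,\|B\|+\|A\|\,|Bw| .
\end{equation}
To see this we may assume $|w|=1$. Given a unit vector $y$, write $B^{-1}y=\alpha w+\alpha'w^\perp$. Then $|\alpha|\leq\|B^{-1}\|=\|B\|$ and $|\alpha'|=|\det(Bw,y)|\leq|Bw|$, and \eqref{e.AB} follows.

Write $A_{2n+1}^{V_m,E}(T^{-n}x)=AB^{-1}$, where $A$ is the product over the sites $1,\dots,n$ and $B^{-1}$ is the product over the sites $-n,\dots,0$. Both have norm at most $Ce^{g(n)+\eta n}$. For $w:=(\psi_1,\psi_0)$ we have $Aw=(\psi_{n+1},\psi_n)$ and $Bw=(\psi_{-n},\psi_{-n-1})$. By \eqref{e.decay} and \eqref{e.AB}, $\|AB^{-1}\|\leq Ce^{4\eta n}\leq e^{\eps n}$.\hfill$\Box$

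\section{Proofs of the Main Results}\label{s.proofs}

\subsection{Concentration of States and Loss of Exponent}

\begin{proposition}\label{p.drop}
Let $V,E,L,c$ be as in Proposition \ref{p.key}. There are $V_m\in\cV_0$ converging to $V$ in $C^r$, and open intervals $I_m$ centered at $E$ with $|I_m|\to0$, such that:
\begin{enumerate}[(1)]
\item $N_{V_m}(I_m)\log\frac1{|I_m|}\geq cL/2$ for all large $m$.
\item $\limsup_m L_{V_m}(E)\leq(1-c/2)L$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Proposition \ref{p.key} with $\eps=L/4$, and write $n=n_m$. For $x\in G_m$, let $\phi$ be the sequence $\psi$ in (c), set to zero outside $[-n,n]$. Then $\|\phi\|\geq1$. The vector $(H_{V_m,x}-E)\phi$ is supported on $\{\pm n,\pm(n+1)\}$, and its norm is at most $2e^{-3Ln/4}$.

Now take a typical $y\in\T^d$. Each time $j$ with $T^jy\in G_m$ gives a translate of such a vector, centered at $j$. By (b), these translates have disjoint supports, and so do their images under $H_{V_m,y}-E$. So
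$$
\|(H_{V_m,y}-E)\phi\|\leq2e^{-3Ln/4}\|\phi\|
$$
for all $\phi$ in their span. Keep the times $n+2\leq j\leq R-n-1$. By the min-max principle, the restriction of $H_{V_m,y}$ to $\{1,\dots,R\}$ has at least that many eigenvalues within $2e^{-3Ln/4}$ of $E$.

Let $I_m$ have length $e^{-Ln/2}$. For large $m$, the ergodic theorem and (D1) give $N_{V_m}(I_m)\geq\mu(G_m)\geq c/n$. This proves (1).

For (2), fix $\delta\in(0,1)$. When $|I_m|<\delta$, the Thouless formula gives
$$
L_{V_m}(E)\leq\int\log\max(|t-E|,\delta)\,dN_{V_m}(t)-\frac cn\log\frac\delta{|I_m|}.
$$
By (D3), the right side tends to $\int\log\max(|t-E|,\delta)\,dN_V(t)-cL/2$ as $m\to\infty$. This integral decreases to $L$ as $\delta\to0$.
\end{proof}

\subsection{Discontinuity (Theorem \ref{t.A})}\label{ss.proofA}
We show that a generic $V\in\cV$ near $V_*$ has the required properties. In this subsection $J$ ranges over the open intervals which have rational endpoints and meet $F$. Let
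$$
\Phi_J(V):=\inf\{L_V(E):E\in F\cap J\}.
$$

\begin{lemma}\label{l.generic1}
For a residual set of $V\in\cV$, $\Phi_J(V)\leq r\chi/2$ for all $J$.
\end{lemma}
\begin{proof}
By (D5), $\Phi_J$ is upper semi-continuous, so its continuity points form a residual subset of $\cV$. Suppose that it takes a value $\Phi>r\chi/2$ at one of them. Choose $\eps>0$ such that
$$
\Phi-\eps>r\chi/2\qquad\text{and}\qquad(1-c/2)(\Phi+\eps)<\Phi-\eps .
$$
There is a non-empty open set $\mathcal U\subset\cV$ on which $|\Phi_J-\Phi|<\eps$. Take $V\in\mathcal U\cap\cV_0$.

The set $\{E\in F\cap J:L_V(E)<\Phi+\eps\}$ is non-empty and relatively open in $F$. So it has positive $\nu$-measure, and by Lemma \ref{l.regular} it contains a regular energy $E$. Since $L_V(E)>\Phi-\eps>r\chi/2$, Proposition \ref{p.drop}(2) gives $V_m\in\mathcal U$ with $L_{V_m}(E)<\Phi-\eps$. This contradicts the choice of $\mathcal U$.
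\end{proof}

For $k\geq1$, let $\cO_{J,k}$ be the set of $V\in\cV$ for which some open interval $I\subset J$ satisfies
$$
|I|<\tfrac1k\qquad\text{and}\qquad N_V(I)\log\tfrac1{|I|}>cr\chi/4 .
$$
By (D3), $\cO_{J,k}$ is open. Let $\nu_V$ be the restriction of $\nu$ to $\{E:L_V(E)\geq\lambda\}$.

\begin{lemma}\label{l.generic2}
For a residual set of $V\in\cV$, the following holds for all $J$ and $k$: if $\nu_V(J)>0$, then $V\in\cO_{J,k}$.
\end{lemma}
\begin{proof}
The boundary of an open set is nowhere dense. So it is enough to show that $\nu_V(J)>0$ implies $V\in\overline{\cO_{J,k}}$.

Let $\nu'$ be the normalized restriction of $\nu_V$ to $J$. Then $\int L_Vd\nu'\geq\lambda>r\chi/2$. By \eqref{e.ahlfors} and Lemma \ref{l.average}, $\int L_{V'}d\nu'>r\chi/2$ for all $V'\in\cV_0$ close enough to $V$. Since $\nu'$ has no atoms, each such $V'$ has a regular energy $E\in F\cap J$ with $L_{V'}(E)>r\chi/2$. By Proposition \ref{p.drop}(1), $V'\in\overline{\cO_{J,k}}$. Let $V'\to V$.
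\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
By Lemmas \ref{l.average} and \ref{l.background}, \eqref{e.open} defines a non-empty open subset of $\cV$. By Baire's theorem, it contains a potential $V$ which satisfies the conclusions of Lemmas \ref{l.generic1} and \ref{l.generic2}. Since $\int L_Vd\nu>\lambda$, the measure $\nu_V$ is not zero. Let
$$
\cD:=\supp\nu_V\subset F .
$$
Then $\nu(\cD)>0$. By \eqref{e.ahlfors} and the mass distribution principle, $\cD$ has positive $\gamma$-dimensional Hausdorff measure.

Let $E\in\cD$. The set $\{L_V\geq\lambda\}$ is closed by (D5), so $L_V(E)\geq\lambda$. Let $J$ shrink to $E$. Lemma \ref{l.generic1} gives Item (1). Since $\nu_V(J)>0$, Lemma \ref{l.generic2} gives Item (2). Item (3) follows from \eqref{e.open} and sub-multiplicativity.
\end{proof}

\subsection{Slow Large Deviations (Theorem \ref{t.B})}\label{ss.proofB}
Carry out the construction of \S\ref{s.background} with any admissible $\lambda'$ and $\gamma$. Let
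$$
\cX_0:=\{(V,E)\in\cV_0\times F:E\text{ is regular for }V,\ L_V(E)>\lambda\}.
$$
This set is non-empty, by Lemmas \ref{l.regular} and \ref{l.background}. Let $\cX$ be its closure in $\cV\times F$. By (D5), $L_V(E)\geq\lambda$ on $\cX$. Let $\mathcal W_k$ be the set of $(V,E)\in\cX$ such that
$$
\mu\{x:\log\|A_n^{V,E}(x)\|<n/k\}>b_n\qquad\text{for some }n\geq k .
$$
By Fatou's lemma, $\mathcal W_k$ is open in $\cX$. We will show that it is dense. Then any point of $\bigcap_k\mathcal W_k$ satisfies the theorem.

Fix $k$ and $(V,E)\in\cX_0$. Choose $K_0\geq1$ such that $\|A^{V',E'}(x)\|\leq e^{K_0}$ whenever $\|V'-V\|_\infty\leq1$ and $E'\in F$. Apply Proposition \ref{p.key} with $\eps:=1/(4kK_0)$. Fix $\delta\in(0,1)$ such that $2\delta<L_V(E)-\lambda$, and let $\rho_m:=e^{-\delta n_m}$.

The exponent of $V_m$ at $E$ may be too small for $(V_m,E)$ to lie in $\cX$. We repair this by moving the energy by at most $\rho_m$.

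\medskip\noindent
\emph{Step 1: For large $m$, there is $E_m$ such that $|E_m-E|\leq\rho_m$ and $(V_m,E_m)\in\cX_0$.}

Let $\nu_m$ be the normalized restriction of $\nu$ to $[E-\rho_m,E+\rho_m]$. By \eqref{e.ahlfors}, $\nu_m(I)\leq C(|I|/\rho_m)^\gamma$ for all intervals $I$. We compare the functions
$$
P_{\nu_m}(t)=\int\log|t-E'|\,d\nu_m(E')\qquad\text{and}\qquad f_m(t):=\log\max(|t-E|,\rho_m).
$$
The bound on $\nu_m$ gives $P_{\nu_m}\geq\log\rho_m-C$ everywhere. For $|t-E|\geq2\rho_m$ we have $|P_{\nu_m}(t)-f_m(t)|\leq2\rho_m/|t-E|$. So $f_m-P_{\nu_m}$ is bounded above by a constant, and it tends to zero uniformly outside each neighborhood of $E$. Since $N_{V_m}\to N_V$ weakly and $N_V$ has no atoms,
$$
\int L_{V_m}d\nu_m=\int P_{\nu_m}\,dN_{V_m}\geq\int f_m\,dN_{V_m}-o(1).
$$

On a fixed interval which contains all the spectra, $f_m$ has total variation at most $2\delta n_m+C$. Integrate by parts, and use (D4) and Proposition \ref{p.key}(a):
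$$
\int f_m\,dN_{V_m}\geq\int f_m\,dN_V-\frac{2\delta n_m+C}{n_m}\geq L_V(E)-2\delta-o(1).
$$
Thus $\int L_{V_m}d\nu_m>\lambda$ for large $m$. Since $\nu_m$ has no atoms, Step 1 follows from Lemma \ref{l.regular}.

\medskip\noindent
\emph{Step 2: $(V_m,E_m)\in\mathcal W_k$ for large $m$.}

Let $n:=\lfloor\delta n_m/(4K_0)\rfloor$. For large $m$, $\sqrt{n_m}\leq n\leq n_m$. Suppose $x\in G_m$ and $0\leq j\leq\eps n$. By Proposition \ref{p.key}(d),
$$
\|A^{V_m,E}_{2n+1}(T^{j-n}x)\|\leq e^{\eps n+2K_0j}\leq e^{3n/(4k)}.
$$
Replacing $E$ by $E_m$ changes this matrix by at most $(2n+1)e^{2K_0n}\rho_m$, which tends to zero. So for large $m$,
$$
\log\|A_{2n+1}^{V_m,E_m}\|<\frac{2n+1}k\qquad\text{on }\bigcup_{0\leq j\leq\eps n}T^{j-n}G_m .
$$
By Proposition \ref{p.key}(a) and (b), this union has measure at least $\eps nc/n_m$. This tends to $\eps c\delta/(4K_0)>0$, whereas $b_{2n+1}\to0$. Step 2 follows.

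\medskip
Since $(V_m,E_m)\to(V,E)$, the set $\mathcal W_k$ is dense in $\cX$.\hfill$\Box$

\appendix
\section{Perturbations of Hyperbolic Matrix Products}\label{a.ruelle}

\begin{proof}[Proof of Lemma \ref{l.ruelle}]
Let $w$ span the stable line, and let $v$ be a vector outside it. Let $Q_n$ be the matrix with columns $e^{-Ln}A_{0,n}v$ and $e^{Ln}A_{0,n}w$. Its determinant is a non-zero constant and $\|Q_n\|\leq e^{o(n)}$, so $\|Q_n^{-1}\|\leq e^{o(n)}$. By construction,
$$
Q_n^{-1}A_nQ_{n-1}=\diag(e^L,e^{-L}).
$$
Every matrix close enough to $\diag(e^L,e^{-L})$ has norm at most $e^{L+\eps/2}$ and preserves the cone $\{|y_2|\leq|y_1|\}$. On this cone it multiplies $|y_1|$ by at least $e^{L-\eps/2}$.

In the setting of (2),
$$
\|Q_n^{-1}A_n'Q_{n-1}-\diag(e^L,e^{-L})\|\leq C\delta e^{-\kappa'n/2}.
$$
So if $\delta$ is small, all the matrices $Q_n^{-1}A'_nQ_{n-1}$ have the properties above. Moreover $Q_0^{-1}v'$ lies in the cone, because $Q_0^{-1}v=(1,0)$. Hence
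$$
|Q_j^{-1}A'_{0,j}v'|\geq\tfrac12e^{(L-\eps/2)j},\qquad\|Q_j^{-1}A'_{i,j}Q_i\|\leq e^{(L+\eps/2)(j-i)}.
$$
Since $\|Q_n^{\pm1}\|\leq Ce^{\eps n/4}$, this proves (2).

In the setting of (1), $Q_n^{-1}A_n'Q_{n-1}\to\diag(e^L,e^{-L})$. So for every $\eps$, the same argument applies from some index on. The finitely many earlier factors are invertible, and they do not affect the growth rate of the norm.
\end{proof}

\end{document}
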